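\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bG}{\mathbf G}\newcommand{\bT}{\mathbf T}
\newcommand{\bB}{\mathbf B}\newcommand{\bN}{\mathbf N}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}\newcommand{\ft}{\mathfrak t}
\newcommand{\cO}{\mathcal O}\newcommand{\bO}{\bar{\mathcal O}}
\newcommand{\bF}{\bar F}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}

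\begin{document}
\title[The uniform bound for orbital integrals]{The Optimal Exponent in the Uniform Bound for $p$-adic Orbital Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponent in the uniform bound for orbital integrals of Shin--Templier and Cluckers--Gordon--Halupczok. On an unramified $p$-adic group, every normalized orbital integral of the spherical Hecke function $\tau_\lambda$ is at most $q^{\ip{\rho,\lambda}}$ times a polynomial in $\lambda$, uniformly in the prime. This holds for all conjugacy classes, semisimple or not, and for twisted classes. The proof has two ingredients: (i) a B\'ezout bound for $p$-adic integrals of algebraic functions, and (ii) an estimate for the Wall form of a conjugacy class. We deduce that orbital integrals are uniformly tempered, and we bound adelic orbital integrals.
\end{abstract}

\maketitle
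\tableofcontents

\section{Introduction}

\subsection{Uniform bounds for orbital integrals}

Let $F$ be a finite extension of $\Q_p$, with ring of integers $\cO_F$, uniformizer $\varpi$ and residue field of size $q$. Let $G$ be an unramified connected reductive group over $F$, and let $K\le G(F)$ be a hyperspecial subgroup. The double cosets of $K$ are the sets $K\lambda(\varpi)K$, where $\lambda$ is a dominant cocharacter of a maximal split torus. Denote their indicator functions by $\tau_\lambda$, and denote half the sum of the positive absolute roots by $\rho$. For a semisimple $\gamma\in G(F)$ with connected centralizer $M_\gamma$, set
\[
D(\gamma):=\det\bigl(1-\Ad\gamma\mid \operatorname{Lie}G/\operatorname{Lie}M_\gamma\bigr),
\qquad
O_\gamma(f):=\int_{G(F)/M_\gamma(F)}f(x\gamma x^{-1})\,dx,
\]
where both groups carry Gross's canonical measure (see Section~\ref{subsec:haar}).

In their work on Sato--Tate equidistribution in families, Shin and Templier needed to bound $O_\gamma(\tau_\lambda)$ while $\gamma$, $\lambda$ and $p$ all vary \cite[Theorem 7.3]{ST16}. In the form given by Cluckers, Gordon and Halupczok \cite[Appendix B]{ST16}, their bound says that for large $p$,
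\begin{equation}\label{eq:ST}
|D(\gamma)|^{1/2}\,O_\gamma(\tau_\lambda)\le q^{a+b\|\lambda\|},
\end{equation}
for some $a$ and $b$ depending on the root datum. The proof of \eqref{eq:ST} is model-theoretic, and it leaves the following open.

\begin{problem}\label{prob}
Find the true exponent of $q$ in \eqref{eq:ST}. In particular, can $q^a$ be replaced by a constant?
\end{problem}

The second question matters in the trace formula, where local bounds are multiplied over the primes dividing a discriminant. A constant loss at each prime costs an $\epsilon$-th power of the discriminant, while a loss of $q^a$ costs a fixed power. Bounds of this type are used, for example, in \cite{Mat17,KST20,BM24}.

\begin{notation}\label{not}
We write $X\ll Y$ if $X\le cY$, with $c$ as follows. There is a number $p_0$, depending only on the absolute root datum of $G$. For $p>p_0$ the constant $c$ depends only on this root datum, and for $p\le p_0$ it may also depend on $[F:\Q_p]$. Further dependence of $c$ and $p_0$ is shown by subscripts. We write $X\asymp Y$ if $X\ll Y\ll X$. Thus, for a group over a number field, one constant serves all finite places.
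\end{notation}

Let us recall the earlier work. For a fixed field and a fixed test function, normalized orbital integrals were shown to be bounded by Harish-Chandra \cite{HC70} for regular $\gamma$, and by Kottwitz \cite[Appendix A]{ST16} for all semisimple $\gamma$. For $\lambda=0$ more is known. Yun \cite{Yun13} gave explicit bounds for regular elements of $GL_n$. Cluckers, Glazer and Hendel \cite[Theorem A]{CGH23} bounded, uniformly in $p$, the volumes of the fibers of flat morphisms whose fibers have rational singularities; through the Steinberg map, this applies to regular classes. Fr\c{a}czyk, Hurtado and Raimbault \cite[Section 6]{FHR26} obtained local bounds with no multiplicative constant, at the price of an unspecified exponent.

For general $\lambda$, the answer is suggested by geometry in equal characteristic. The dimension formulas for affine Springer fibers \cite{KL88,Bez96} and for their analogues in the group \cite{Bou15,Chi22} predict the exponent $\ip{\rho,\lambda}$ for regular $\gamma$. They do not give a uniform count of points, because the complexity of these varieties grows with $\gamma$ and $\lambda$.

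\subsection{Results}

The following special case of our main theorem solves Problem~\ref{prob}.

\begin{thm}\label{thm:ss}
Let $G$ be unramified. For every dominant $\lambda$,
\[
q^{\ip{\rho,\lambda}}\;\le\;\sup_\gamma\,|D(\gamma)|^{1/2}O_\gamma(\tau_\lambda)\;\ll\;(1+\ip{\rho,\lambda})^{\dim G}\,q^{\ip{\rho,\lambda}},
\]
where $\gamma$ runs over all semisimple elements of $G(F)$.
\end{thm}

Now let $G$ be any connected reductive group over $F$. Let $\bG$ be the split group over $\Z$ with the same absolute root datum, with split maximal torus $\bT$ and root system $\Phi$. Fix a finite extension $E/F$ and an isomorphism $G_E\cong\bG_E$. For $t\in\bT(E)$, denote
\[
\Delta(t):=\prod_{\alpha\in\Phi}\max(1,|\alpha(t)|).
\]
By a \emph{class} we mean the geometric conjugacy class $C\subset G$ of an arbitrary element of $G(F)$. The manifold $C(F)$ carries a natural invariant measure $\mu_C$ (Definition~\ref{def:mu}). For semisimple $C$, it is essentially the sum of the normalized orbital integrals over the rational classes in $C$ (Lemma~\ref{lem:compare}). Our main theorem is the following.

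\begin{thm}\label{thm:main}
For every class $C$ and every $t\in\bT(E)$,
\[
\mu_C\bigl(C(F)\cap\bG(\cO_E)\,t\,\bG(\cO_E)\bigr)\ll_{[E:F]}(1+\log_q\Delta(t))^{\dim C}\,\Delta(t)^{1/2}.
\]
\end{thm}

The same argument bounds twisted orbital integrals, such as those of unramified base change and of $GL_n$ twisted by duality.

\begin{thm}\label{thm:twisted}
Let $G$ be unramified, and let $\theta$ be an automorphism of finite order of its reductive $\cO_F$-model which preserves a pinning. For every geometric $\theta$-conjugacy class $C$ of an element of $G(F)$, and every dominant $\lambda$,
\[
\mu_C(\tau_\lambda)\ll(1+\ip{\rho,\lambda})^{\dim C}\,q^{\ip{\rho,\lambda}}.
\]
Here the constants also depend on the actions of $\theta$ and Frobenius on the root datum.
\end{thm}

We give two applications. Over a fixed field, orbital integrals are tempered distributions, by work of Harish-Chandra \cite{HC73} and Clozel \cite{Clo91}. We show that a single Schwartz seminorm controls all of them, uniformly in the field.

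\begin{cor}\label{cor:temp}
Let $G$ be unramified. Let $f$ be a measurable function on $G(F)$ such that $|f|\le q^{-\ip{\rho,\lambda}}(1+\ip{\rho,\lambda})^{-\dim G-1}$ on $K\lambda(\varpi)K$, for every $\lambda$. Then $\mu_C(|f|)\ll1$ for every class $C$.
\end{cor}

Next, let $G$ be a simply connected semisimple group over a number field $k$, with a reductive model outside a finite set $S$ of finite places. Fix compact open subgroups $K_v$ for $v\in S$. Given dominant cocharacters $(\lambda_v)_{v\notin S}$, almost all zero, denote
\[
\tau:=\prod_{v\in S}\mathbf 1_{K_v}\prod_{v\notin S}\tau_{\lambda_v},\qquad
Q:=\prod_{v\notin S}q_v^{\ip{2\rho,\lambda_v}},
\]
where $v$ runs over finite places. Let $|\cdot|_\infty$ be the product of the normalized archimedean absolute values.

\begin{cor}\label{cor:global}
For every $\epsilon>0$ there is $c_\epsilon$, independent of $\gamma$ and $(\lambda_v)$, such that for all semisimple $\gamma\in G(k)$,
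\[
\prod_{v<\infty}O_\gamma(\tau_v)\le c_\epsilon\,Q^{\epsilon}\,\bigl(|D(\gamma)|_\infty\,Q\bigr)^{1/2+\epsilon}.
\]
\end{cor}

The polynomial factor in Theorem~\ref{thm:ss} cannot be removed (Remark~\ref{rem:log}). We do not determine its optimal degree, and we do not treat fields of positive characteristic.

\subsection{Strategy}

We do not use germ expansions or descent to centralizers. Instead, we put $\gamma\in C(F)$ into triangular form by an integral matrix $k$. This is impossible over $F$ when $\gamma$ is elliptic. It is possible over an extension of bounded degree, and $k$ can be chosen to be an algebraic function of $\gamma$. The proof then has two parts.

The first part is a volume estimate. If $f_1,\dots,f_m$ are algebraic functions of bounded degree on $F^m$, then the integral of $|df_1\wedge\dots\wedge df_m|$ over the region $|f_i|\le1$ is bounded independently of $q$, even though the $f_i$ are not $F$-valued. This is a variant of the familiar bound for volume by degree; see \cite{YC04} for the real case and \cite{Oes82} for the $p$-adic case.

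The second part is pointwise. The measure $\mu_C$ is $|\det\beta|^{1/2}$, for a bilinear form $\beta$ on the tangent bundle of $C$. Consider tangent vectors along which $k$ and the Cartan coordinates of $\gamma$ vary slowly. On these, we show that $\beta$ is an integral form plus one term of rank one and size $|\alpha(t)|$ for each positive root $\alpha$. Hence its determinant is at most $\Delta(t)$. The main point is to follow a Borel subalgebra along the whole segment from the origin to $t$ in the building, much as in the path model of \cite{KM08}. This requires logarithmic derivatives, which produce the polynomial factor.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} fixes the measures and the coordinates. The two parts above are carried out in Sections~\ref{sec:vol} and~\ref{sec:wall}. They are combined in Section~\ref{sec:proof} to prove the three theorems. Section~\ref{sec:app} contains the applications.

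\section{Preliminaries}\label{sec:prelim}

In this section we define $\mu_C$, compare it with the usual orbital integrals, and record rational forms of the Iwasawa and Cartan decompositions.

\subsection{Groups and root data}\label{subsec:groups}

Let $\bF$ be an algebraic closure of $F$, with the absolute value for which $|\varpi|=q^{-1}$, and let $\bO$ be its valuation ring. The Haar measure on $F$ gives $\cO_F$ volume $1$.

Let $\bB=\bT\bN$ and $\bB^-=\bT\bN^-$ be opposite Borel subgroups of $\bG$, and let $\Phi^+$ be the roots of $\bN$. Let $\mathcal W$ be the group of $\Z$-points of the normalizer of $\bT$. It is finite, and it maps onto the Weyl group $W$. We write $\fg,\fb,\fn,\ft$ for the Lie algebras over $\bF$. The Lie algebra of $\bG$ over $\Z$ has a Chevalley basis, consisting of a basis of $X_*(\bT)$ and root vectors $e_\alpha$ with $[e_\alpha,e_{-\alpha}]=\pm\alpha^\vee$. Let $\|X\|$ be the largest absolute value of a coordinate of $X\in\fg$ in this basis, and let $L$ be the unit ball.

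Fix a closed embedding $\bG\hookrightarrow SL_n$ over $\Z$. Then $L=\fg\cap\mathrm{Mat}_n(\bO)$. The form
\[
\ip{X,Y}:=\operatorname{tr}(XY)
\]
is invariant, takes integer values on the Chevalley basis, and satisfies $\ip{\fn,\fb}=0$. It is nondegenerate on $\fg$, because it is positive definite on $X_*(\bT)$ and $2\ip{e_\alpha,e_{-\alpha}}=\pm\ip{\alpha^\vee,\alpha^\vee}$.

\subsection{Measures on conjugacy classes}

A class $C$ is a smooth, geometrically irreducible variety over $F$. Let $m=\dim C$. For $\gamma\in C(\bF)$ and $A=\Ad\gamma$, right translation identifies $T_\gamma C$ with $(1-A)\fg$.

\begin{defn}\label{def:mu}
The \emph{Wall form} on $T_\gamma C$ is
\[
\beta\bigl((1-A)X,(1-A)Y\bigr):=\ip{(1-A)X,Y}.
\]
In local coordinates $x_1,\dots,x_m$ on $C(F)$, define
\[
d\mu_C:=\bigl|\det\beta(\partial/\partial x_i,\partial/\partial x_j)\bigr|^{1/2}\,dx_1\cdots dx_m .
\]
\end{defn}

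The form $\beta$ is well defined because $\ker(1-A)$ is orthogonal to $(1-A)\fg$. It is nondegenerate and invariant under conjugation. Hence $\mu_C$ is a $G(F)$-invariant measure, and proper closed subvarieties of $C$ are null sets. This form was attached to isometries by Wall \cite{Wal63}. Its skew-symmetric part is a multiple of the $2$-form of \cite{AMM98}, and $\mu_C$ is the analogue of the Liouville measure of \cite{AMW02}.

\subsection{Canonical Haar measures}\label{subsec:haar}

Let $H$ be a connected reductive group over $F$. Let $\omega^0_H$ be the invariant top form on $H_{\bF}$ which takes the value $\pm1$ on a Chevalley basis. It is unique up to sign, and $|\omega_H^0|$ is a Haar measure on $H(F)$. By the theorem of Gross and Gan \cite{GG99}, the canonical measure of \cite{Gro97} equals
\begin{equation}\label{eq:GG}
L_H\cdot q^{a(H)/2}\,|\omega^0_H|.
\end{equation}
Here $a(H)\ge0$ is the Artin conductor of the motive of $H$, and $L_H$ is a local $L$-value. The latter is a product of at most $\operatorname{rank}H$ factors $(1-\zeta q^{-d})^{-1}$ with $|\zeta|=1$ and $d\ge1$, so $2^{-\operatorname{rank}H}\le L_H\le2^{\operatorname{rank}H}$. If $H$ is unramified, then $a(H)=0$ and hyperspecial subgroups have volume $1$.

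\begin{lem}\label{lem:compare}
Let $C$ be a semisimple class and let $f\ge0$. Then
\[
\sum_\gamma q^{a(M_\gamma)/2}\,|D(\gamma)|^{1/2}\,O_\gamma(f)\asymp q^{a(G)/2}\mu_C(f),
\]
where $\gamma$ runs over representatives of the $G(F)$-orbits in $C(F)$.
\end{lem}

\begin{proof}
The orbit map $G(F)/M_\gamma(F)\to C(F)$ is a local isomorphism onto the orbit of $\gamma$. Its fibers all have the same size, which is at most $|W|$. The pull-back of $\mu_C$ is invariant, so it is a multiple of $|\omega_G^0|/|\omega^0_{M_\gamma}|$.

We compute this multiple on the tangent space at the base point, after conjugating $\gamma$ into $\bT(\bF)$. The vectors $e_\alpha$ with $\alpha(\gamma)\ne1$ form a basis of this space, and $\omega_G^0/\omega^0_{M_\gamma}$ takes the value $\pm1$ on it. In this basis, the form $\ip{(1-A)X,Y}$ has determinant
\[
\pm D(\gamma)\prod_{\alpha(\gamma)\neq1}\ip{e_\alpha,e_{-\alpha}}.
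\]
The product divides a nonzero integer depending only on $\bG$, so its absolute value is $\asymp1$. The claim follows from \eqref{eq:GG}.
\end{proof}

\subsection{Iwasawa and Cartan coordinates}

Call $t\in\bT(E)$ \emph{expanding} if $|\alpha(t)|\ge1$ for all $\alpha\in\Phi^+$. Every element of $\bT(E)$ has an expanding conjugate under $\mathcal W$.

\begin{lem}\label{lem:coords}
\begin{enumerate}
\item Every $g\in\bG(\bF)$ can be written as $g=wub$, with $w\in\mathcal W$, $u\in\bN^-(\bO)$ and $b\in\bB(\bF)$.
\item If $t$ is expanding, every $\gamma\in\bG(\bO)t\bG(\bO)$ can be written as $\gamma=w_1b_1\,t\,u_2w_2$, with $w_1,w_2\in\mathcal W$, $b_1\in\bB^-(\bO)$ and $u_2\in\bN(\bO)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The scheme $\bG/\bB$ is proper over $\Z$, so $g\bB$ is an $\bO$-point of it. It is covered by the open subschemes $w\bN^-\bB/\bB\cong\bN^-$. As $\bO$ is a local ring, the point lies in one of them.

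(2) We have $t^{-1}\bB(\bO)t\subset\bB(\bO)$. So by (1) we may write $\gamma=w_1ut\kappa$, with $u\in\bN^-(\bO)$ and $\kappa\in\bG(\bO)$. Applying (1) to $\kappa^{-1}$ and the opposite Borel subgroup gives $\kappa=b\,u_2w_2$, with $b\in\bB^-(\bO)$ and $u_2\in\bN(\bO)$. Now take $b_1=u\cdot tbt^{-1}\in\bB^-(\bO)$.
\end{proof}

For fixed $w$, the element $u$ in (1) is a regular function of $g$ on a translate of the big cell. For fixed $w_1,w_2,t$, the same is true of $b_1$ and $u_2$ as functions of $\gamma$. These rational functions are defined over $E$, and their degrees are bounded in terms of $\bG$ alone.

\section{Bounds on volumes of algebraic functions}\label{sec:vol}

In this section we bound integrals over $F^m$ of Jacobians of algebraic functions. The following setting is fixed throughout.

Let $E_1/F$ be a finite extension, and let $Z\subset\mathbb A^N$ be a geometrically irreducible variety of dimension $m\geq 1$ over $E_1$. Let $x=(x_1,\dots,x_m)$ and $f=(f_1,\dots,f_m)$ be tuples of rational functions on $Z$ over $E_1$, with the $x_i$ algebraically independent. Suppose that $d$ is an upper bound for $N$, $[E_1:F]$, $\deg Z$, and the degrees of numerators and denominators of these functions. In this section, \emph{bounded} means bounded in terms of $d$. Let $Z^\circ$ be the dense open set on which $Z$ is smooth, the functions are regular and $x$ is \'etale. On $Z^\circ$, denote $J:=\det(\partial f_i/\partial x_j)$.

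\begin{prop}\label{prop:vol}
For all $r_1,\dots,r_m>0$ and all $R\ge0$,
\begin{align}
\int_{F^m}\sum_{\substack{z\in Z^\circ(\bF),\ x(z)=a\\ |f_i(z)|\le r_i\ \forall i}}|J(z)|\,da&\ll_d r_1\cdots r_m,\label{eq:vol1}\\
\int_{F^m}\sum_{\substack{z\in Z^\circ(\bF),\ x(z)=a\\ |f_i(z)|\le1\ \forall i}}\frac{|J(z)|}{\prod_i\max(|f_i(z)|,q^{-R})}\,da&\ll_d(1+R)^m.\label{eq:vol2}
\end{align}
\end{prop}

\begin{proof}
Over a dense open subset of $\mathbb A^m$, the map $x\colon Z^\circ\to\mathbb A^m$ is finite \'etale. Its degree $\ell$ is bounded, by B\'ezout's theorem. Let $U\subset F^m$ be the set of $F$-points of this subset. It is open and has full measure.

Let $E'$ be the compositum of all extensions of $F$ of degree at most $\ell[E_1:F]$. It is Galois over $F$, and $[E':F]\ll_d1$. Indeed, if $p>\ell[E_1:F]$ then all these extensions are tame, and their number is bounded. For each of the remaining $p$, the field $\Q_p$ has finitely many extensions of any given degree.

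All points of $Z^\circ$ above $U$ are $E'$-rational. Cut $U$ into disjoint balls on which the inverse function theorem applies. This gives $\ell$ analytic sections $U\to Z^\circ(E')$ which enumerate the fibers, and it suffices to treat one such section $z(a)$.

We first prove \eqref{eq:vol1}. Lowering $r_i$ to the nearest element of $|E'^\times|$ does not change the integral. After rescaling $f_i$ by an element of $E'^\times$, we may therefore assume that $r_i=1$. Let $(\varepsilon_l)$ be an $\cO_F$-basis of $\cO_{E'}$, let $(\varepsilon_l^*)$ be the dual basis for the trace, and write
\[
f_i(z(a))=\sum_l\varepsilon_l\,\varphi_{il}(a),\qquad
\varphi_{il}(a)=\sum_{\sigma\in\operatorname{Gal}(E'/F)}\sigma\bigl(\varepsilon_l^*f_i(z(a))\bigr).
\]
The functions $\varphi_{il}\colon U\to F$ are analytic, and they take values in $\cO_F$ on the domain of integration. By multilinearity, $|J(z(a))|$ is at most the largest of the numbers $|\det\varphi'(a)|$, where $\varphi$ runs over the $[E':F]^m$ maps $(\varphi_{1l_1},\dots,\varphi_{ml_m})$. So it suffices to show, for each such map $\varphi=(\varphi_1,\dots,\varphi_m)$, that
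\begin{equation}\label{eq:phi}
\int_{\varphi^{-1}(\cO_F^m)}|\det\varphi'(a)|\,da\ll_d1 .
\end{equation}

The image of $Z$ under $(x,f_i)$ lies in a hypersurface of bounded degree. Since $\sigma(a)=a$, each summand of $\varphi_i(a)$ is therefore a root of $P(a,\cdot)$, for some nonzero $P\in E'[x,y]$ of bounded degree which does not depend on $a$. Form the polynomial over $E'(x)$ whose roots are all the sums obtained by choosing one root of each of these $P$. Clear its denominators and remove repeated factors. We obtain $P_i\in E'[x,y]$ of degree $\ll_d1$ such that
\[
P_i(a,\varphi_i(a))=0,\qquad \partial_yP_i(a,\varphi_i(a))\ne0,
\]
for all $a\in U$ outside a hypersurface. Remove these hypersurfaces from $U$.

Differentiation gives $\partial_{x_j}P_i=-\partial_yP_i\cdot\partial_j\varphi_i$. Hence, for $b\in F^m$, every $a\in U$ with $\varphi(a)=b$ and $\det\varphi'(a)\ne0$ is a nondegenerate solution of the system $P_i(a,b_i)=0$, $1\le i\le m$. There are at most $\prod_i\deg P_i$ such solutions. Since $\cO_F^m$ has volume $1$, the change of variables formula gives \eqref{eq:phi}.

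For \eqref{eq:vol2}, note that each $r_i:=\max(|f_i(z(a))|,q^{-R})$ takes at most $2+[E':F]R$ values on the domain of integration. Split the domain according to $(r_1,\dots,r_m)$, and apply \eqref{eq:vol1} to each piece.
\end{proof}

\section{Bounds on the Wall form}\label{sec:wall}

In this section we prove the pointwise estimate for $\det\beta$. Fix an expanding $t\in\bT(E)$ and write $\Delta=\Delta(t)=\prod_{\alpha\in\Phi^+}|\alpha(t)|$.

\subsection{A family of norms}

For rational $s\in[0,1]$, choose $t_s\in\bT(\bF)$ with $|\alpha(t_s)|=|\alpha(t)|^s$ for all roots $\alpha$. Define
\[
\|X\|_s:=\|\Ad(t_s)^{-1}X\|,\qquad L_s:=\Ad(t_s)L.
\]
Thus $L_0=L$ and $L_1=\Ad(t)L$. Write $X=X^++X^0+X^-$ for the decomposition of $X\in\fg$ into its positive, toral and negative parts. The following are immediate from the definitions.
\begin{enumerate}
\item[(N1)] $|\ip{X,Y}|\le\|X\|_s\|Y\|_s$, and $\|X\|_s\le\Delta^{|s-s'|}\|X\|_{s'}$.
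\item[(N2)] $\|X\|_s$ is the maximum of $\|X^+\|_s$, $\|X^0\|_s$ and $\|X^-\|_s$. As functions of $s$, these are non-increasing, constant and non-decreasing, respectively.
\end{enumerate}
Inside a Borel subalgebra, one can pair vectors measured at different values of $s$.

\begin{lem}\label{lem:pair}
Let $\fb'\subset\fg$ be any Borel subalgebra and let $X,Y\in\fb'$. Then for all $s,s'$,
\[
|\ip{X^-,Y^+}|\le\|X\|_s\|Y\|_{s'}.
\]
\end{lem}

\begin{proof}
If $s\ge s'$, then by (N1) and (N2),
\[
|\ip{X^-,Y^+}|\le\|X^-\|_s\|Y^+\|_s\le\|X\|_s\|Y\|_{s'}.
\]
If $s<s'$, write
\[
\ip{X^-,Y^+}=\ip{X,Y}-\ip{X^0,Y^0}-\ip{Y^-,X^+}.
\]
The third term satisfies the required bound by the first case, and the second by (N1) and (N2). It remains to treat $\ip{X,Y}$. The matrix $X$ is conjugate to one with entries of absolute value at most $\|X\|_s$, so its eigenvalues are at most $\|X\|_s$. Likewise, those of $Y$ are at most $\|Y\|_{s'}$. Since $X$ and $Y$ are simultaneously triangularizable, $\operatorname{tr}(XY)$ is a sum of products of their eigenvalues.
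\end{proof}

\subsection{Moving Borel subalgebras}

Let $V=\bigwedge^{|\Phi^+|}\fg$. Give it the basis induced by the Chevalley basis, and the corresponding maximum norm. The basis vector $\psi_0:=\bigwedge_{\alpha\in\Phi^+}e_\alpha$ spans a line whose stabilizer in $\fg$ is $\fb$. So the vectors $e_{-\alpha}\psi_0$, for $\alpha\in\Phi^+$, are nonzero and integral, and their weights differ from each other and from that of $\psi_0$. Choose one nonzero coordinate of each, and let $N_0\in\Z$ be the product of these coordinates. Then for $Y\in\fg$,
\begin{equation}\label{eq:N0}
\|Y\psi_0\|\le|N_0|\quad\Longrightarrow\quad Y\in L+\fb .
\end{equation}

\begin{lem}\label{lem:flag}
Let $h\in\bG(\bO)$, $\psi=h\psi_0$ and $\fb'=\Ad(h)\fb$. Suppose that $Y\in\fg$ satisfies
\[
|(Y\psi)_I|\le|N_0|\max(|\psi_I|,\Delta^{-2})
\]
for every coordinate $I$ of $V$. Then $Y\in L_s+\fb'$ for every $s$.
\end{lem}

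\begin{proof}
The element $t_s^{-1}$ acts diagonally on $V$, with entries of absolute value between $\Delta^{-1}$ and $\Delta$. As $\|\psi\|=1$, we have $\|t_s^{-1}\psi\|\ge\Delta^{-1}$. Hence
\[
\|t_s^{-1}Y\psi\|\le|N_0|\max\bigl(\|t_s^{-1}\psi\|,\Delta^{-1}\bigr)=|N_0|\,\|t_s^{-1}\psi\|.
\]
By Lemma~\ref{lem:coords}(1), $t_s^{-1}h=h'b$ with $h'\in\bG(\bO)$ and $b\in\bB(\bF)$. Now $h'$ preserves the norm on $V$, and $b$ multiplies $\psi_0$ by a scalar. So $Y':=\Ad(t_sh')^{-1}Y$ satisfies $\|Y'\psi_0\|\le|N_0|$. By \eqref{eq:N0}, we get $Y\in\Ad(t_sh')(L+\fb)=L_s+\fb'$.
\end{proof}

\subsection{The determinant}

Let $\gamma_0\in C\cap\bB(\bF)$, and let $z$ be a smooth point of a variety $Z$ over $\bF$. Suppose that $g,k,k_1,k_2$ are maps from $Z$ to $\bG$, regular near $z$, such that
\begin{equation}\label{eq:chart}
\gamma:=g\gamma_0g^{-1}=k_1tk_2,\qquad k^{-1}g\in\bB,\qquad k(z),k_1(z),k_2(z)\in\bG(\bO),
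\end{equation}
the first two conditions holding identically near $z$. Put $h:=k_1^{-1}k$. Let $\mathcal F$ be the set of functions consisting of the matrix entries of $k,k_1,k_2$ and the coordinates of $h\psi_0$. Note that $|f(z)|\le1$ for all $f\in\mathcal F$.

\begin{defn}
A tangent vector $\delta\in T_zZ$ is \emph{small} if $|\delta f|\le|N_0|\max(|f(z)|,\Delta^{-2})$ for all $f\in\mathcal F$.
\end{defn}

We also write $\beta$ for the pull-back of the Wall form under $\gamma\colon Z\to C$.

\begin{prop}\label{prop:det}
If $\delta_1,\dots,\delta_m\in T_zZ$ are small, then $|\det\beta(\delta_i,\delta_j)|\le\Delta$.
\end{prop}

\begin{proof}
All functions are evaluated at $z$, and we conjugate everything by $k_1^{-1}$. Put
\[
A:=\Ad(k_1^{-1}\gamma k_1)=\Ad(tk_2k_1),\qquad\fb':=\Ad(h)\fb,\qquad\fn':=\Ad(h)\fn.
\]
Then $AL_0=L_1$. Since $k_1^{-1}\gamma k_1\in h\bB h^{-1}$, we also have $(1-A)\fb'\subset\fn'$.

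\emph{Step 1: the tangent vectors.} Let $\delta$ be small. Write $g=kb$ with $b\in\bB$. Then
\[
\Ad(k_1^{-1})(\delta g\cdot g^{-1})=\xi+\eta,\qquad
\xi:=\Ad(k_1^{-1})(\delta k\cdot k^{-1}),\quad \eta:=\Ad(h)(\delta b\cdot b^{-1}),
\]
with $\xi\in L_0$ and $\eta\in\fb'$. Differentiating the two expressions for $\gamma$ in \eqref{eq:chart} gives
\[
\Ad(k_1^{-1})(\delta\gamma\cdot\gamma^{-1})=(1-A)(\xi+\eta)=k_1^{-1}\delta k_1+\Ad(t)(\delta k_2\cdot k_2^{-1}).
\]
The last term lies in $L_1$. Denote
\[
\nu:=(1-A)\eta\in\fn',\qquad Y:=\delta h\cdot h^{-1}=\xi-k_1^{-1}\delta k_1 .
\]
As $A\xi\in L_1$, we obtain
\begin{equation}\label{eq:ends}
Y\in L_0,\qquad Y+\nu\in L_1 .
\end{equation}
In particular $\nu\in L_0+L_1$, so (N2) gives
\begin{equation}\label{eq:nu}
\nu^+\in L_1,\qquad \nu^\flat:=\nu^0+\nu^-\in L_0 .
\end{equation}

\emph{Step 2: an integrality property.} Fix an integer $M\ge1$. Since $\delta(h\psi_0)=Yh\psi_0$, Lemma~\ref{lem:flag} provides $\nu_j\in\fb'$ with $Y+\nu_j\in L_{j/M}$, for $0\le j\le M$. By \eqref{eq:ends}, we may take $\nu_0=0$ and $\nu_M=\nu$. The differences $X_j=\nu_j-\nu_{j-1}$ lie in $L_{(j-1)/M}+L_{j/M}$. Hence, by (N1),
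\begin{equation}\label{eq:chain}
\nu=\sum_{j=1}^MX_j,\qquad X_j\in\fb',\qquad\|X_j\|_{j/M}\le\Delta^{1/M}.
\end{equation}
Let $\tilde\delta$ be a second small vector, with associated elements $\tilde\xi,\tilde\eta,\tilde\nu$. Decompose both $\nu$ and $\tilde\nu$ as in \eqref{eq:chain}. Lemma~\ref{lem:pair} and the ultrametric inequality give $|\ip{\nu^-,\tilde\nu^+}|\le\Delta^{2/M}$. Letting $M\to\infty$, we conclude that
\begin{equation}\label{eq:key}
\ip{\nu^\flat,\tilde\nu^+}=\ip{\nu^-,\tilde\nu^+}\in\bO .
\end{equation}

\emph{Step 3: the Gram matrix.} By definition,
\[
\beta(\delta,\tilde\delta)=\ip{(1-A)\xi+\nu,\ \tilde\xi+\tilde\eta}.
\]
As $A$ is an isometry, $\ip{(1-A)\xi,\tilde\eta}=-\ip{A\xi,\tilde\nu}$. Therefore
\begin{equation}\label{eq:beta}
\beta(\delta,\tilde\delta)=\ip{\xi,\tilde\xi}-\ip{A\xi-\nu,\ \tilde\xi+\tilde\nu}+\ip{\nu,\ \tilde\eta-\tilde\nu}.
\end{equation}
The first term lies in $\bO$, and the third vanishes because $\ip{\fn',\fb'}=0$. For the second, put
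\[
P:=A\xi-\nu^+\in L_1,\qquad\tilde S:=\tilde\xi+\tilde\nu^\flat\in L_0.
\]
Then
\[
\ip{A\xi-\nu,\tilde\xi+\tilde\nu}=\ip{P,\tilde S}+\ip{P,\tilde\nu^+}-\ip{\nu^\flat,\tilde S}-\ip{\nu^\flat,\tilde\nu^+}.
\]
The last three terms lie in $\bO$, by (N1), \eqref{eq:nu} and \eqref{eq:key}. Moreover $P^0+P^-\in L_0$. So modulo $\bO$,
\[
\beta(\delta,\tilde\delta)\equiv-\ip{P^+,\tilde S}=\sum_{\alpha\in\Phi^+}\alpha(t)\,u_\alpha(\delta)\,v_\alpha(\tilde\delta).
\]
Here $u_\alpha(\delta)\in\bO$ is the $e_\alpha$-coordinate of $\Ad(t)^{-1}P$, and $v_\alpha(\tilde\delta):=-\ip{e_\alpha,\tilde S}\in\bO$.

Thus the Gram matrix of $\delta_1,\dots,\delta_m$ equals $B_0+\sum_{\alpha\in\Phi^+}\alpha(t)B_\alpha$, where all the matrices have entries in $\bO$ and each $B_\alpha$ has rank at most one. The polynomial $\det(B_0+\sum_\alpha y_\alpha B_\alpha)$ has coefficients in $\bO$, and it has degree at most one in each $y_\alpha$. Its value at $y_\alpha=\alpha(t)$ therefore has absolute value at most $\prod_{\alpha\in\Phi^+}|\alpha(t)|=\Delta$.
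\end{proof}

\section{Bounds on orbital integrals}\label{sec:proof}

In this section we combine Propositions~\ref{prop:vol} and~\ref{prop:det} to prove the three theorems of the introduction.

\subsection{Proof of the main theorem}

Here \emph{bounded} means bounded in terms of $\bG$ and $[E:F]$.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
We may assume that $t$ is expanding and that $m=\dim C\ge1$. Let $\Sigma$ be the set whose measure we wish to bound.

We begin by parametrizing $C$. Pick $\gamma_1\in C(F)$. The variety of $g\in\bG$ with $g^{-1}\gamma_1g\in\bB$ is nonempty, and it is defined over $E$ by equations of bounded degree. Cutting it by a general $E$-rational linear space gives a point over an extension $E_1/E$ of bounded degree. So there is $\gamma_0\in C\cap\bB(E_1)$.

The map $\gamma\colon\bG\to C$, $g\mapsto g\gamma_0g^{-1}$, is smooth. Choose an affine subspace $\Lambda\subset\mathrm{Mat}_n$ through $1$, defined over $E_1$ and of codimension $\dim\bG-m$, which is transversal at $1$ to the centralizer of $\gamma_0$. Then $\bG\cap\Lambda$ is smooth of dimension $m$ at $1$. Let $Z$ be its component through $1$. It is geometrically irreducible, it is defined over $E_1$, and $\deg Z\le\deg\bG$. The map $\gamma\colon Z\to C$ is \'etale at $1$, and hence dominant.

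Next we choose coordinates. The class $C$ lies in one coset of the derived group, so $\Ad$ has finite fibers on $C$. Hence, among the matrix entries of $\Ad$ in an $F$-basis of $\operatorname{Lie}G$, there are $m$ functions $x_1,\dots,x_m$ which are algebraically independent on $C$. They are defined over $F$. They are also $E$-linear combinations of the entries of $\Ad$ in the Chevalley basis, so their pull-backs to $Z$ have bounded degree. Discarding null sets, we have
\begin{equation}\label{eq:area}
\mu_C(\Sigma)=\int_{F^m}\sum_{y\in\Sigma,\ x(y)=a}\bigl|\det\beta_y(\partial/\partial x_i,\partial/\partial x_j)\bigr|^{1/2}\,da,
\end{equation}
and each $y$ in the sum equals $\gamma(z)$ for some smooth point $z\in Z(\bF)$ at which $x$ is \'etale.

Let $g\colon Z\to\bG$ be the inclusion, and apply Lemma~\ref{lem:coords} to $g(z)$ and $\gamma(z)$. This gives a triple $(w,w_1,w_2)\in\mathcal W^3$ for which the rational maps
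\[
k=wu,\qquad k_1=w_1b_1,\qquad k_2=u_2w_2
\]
are regular at $z$ and satisfy \eqref{eq:chart}. The resulting set $\mathcal F$ depends on $z$ only through this triple. It consists of boundedly many rational functions on $Z$, defined over $E_1$ and of bounded degree. Their differentials span $T_z^*Z$, because $\gamma=k_1tk_2$ is \'etale at $z$.

For $f\in\mathcal F$, choose $r_f\in\bF$ with $|r_f|=\max(|f(z)|,\Delta^{-2})$. Choose $f_1,\dots,f_m\in\mathcal F$ so as to maximize
\[
\frac{|\det(\partial f_i/\partial x_j)(z)|}{\prod_i|r_{f_i}|}.
\]
Let $\delta_1,\dots,\delta_m$ be the basis of $T_zZ$ dual to the forms $df_i/(N_0r_{f_i})$. By Cramer's rule and maximality, $|\delta_jf|\le|N_0r_f|$ for all $f\in\mathcal F$. So every $\delta_j$ is small. By Proposition~\ref{prop:det} and a change of basis,
\[
\bigl|\det\beta_y(\partial/\partial x_i,\partial/\partial x_j)\bigr|^{1/2}
\le\frac{\Delta^{1/2}}{|N_0|^{m}}\cdot\frac{|\det(\partial f_i/\partial x_j)(z)|}{\prod_i\max(|f_i(z)|,\Delta^{-2})}.
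\]
Insert this into \eqref{eq:area}, and sum over the boundedly many choices of $(w,w_1,w_2)$ and $(f_1,\dots,f_m)$. Distinct $y$ come from distinct $z$. So each choice contributes at most $|N_0|^{-m}\Delta^{1/2}$ times the integral in \eqref{eq:vol2}, with $R=2\log_q\Delta$. Since $|N_0|^{-m}\ll1$, the theorem follows.
\end{proof}

\subsection{Unramified groups}

Let $G$ be unramified. Its reductive $\cO_F$-model splits over $\cO_E$, where $E/F$ is unramified of degree equal to the order of Frobenius on the character lattice. This order is bounded in terms of the rank. For $t=\lambda(\varpi)$ we have $KtK\subset\bG(\cO_E)t\bG(\cO_E)$ and $\Delta(t)=q^{\ip{2\rho,\lambda}}$. So Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:unram}
\mu_C(\tau_\lambda)\ll(1+\ip{\rho,\lambda})^{\dim C}q^{\ip{\rho,\lambda}}
\end{equation}
for every class $C$. Combined with Lemma~\ref{lem:compare}, this yields the following bound. It gains the conductor of the centralizer, and it also covers stable orbital integrals.

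\begin{cor}\label{cor:stable}
Let $C$ be a semisimple class, and let $\gamma$ run over representatives of the $G(F)$-orbits in $C(F)$. Then
\[
\sum_\gamma q^{a(M_\gamma)/2}\,|D(\gamma)|^{1/2}\,O_\gamma(\tau_\lambda)\ll(1+\ip{\rho,\lambda})^{\dim C}q^{\ip{\rho,\lambda}}.
\]
\end{cor}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:ss}}]
The upper bound follows from Corollary~\ref{cor:stable}, as $a(M_\gamma)\ge0$. For the lower bound take $\gamma=\lambda(\varpi)$. Then $M_\gamma$ is an unramified Levi subgroup, and $K\cap M_\gamma(F)$ is hyperspecial in it. So the image of $K$ in $G(F)/M_\gamma(F)$ has volume $1$, and $O_\gamma(\tau_\lambda)\ge1$. Finally,
\[
|D(\gamma)|=\prod_{\ip{\alpha,\lambda}\ne0}\bigl|1-\varpi^{\ip{\alpha,\lambda}}\bigr|=q^{\ip{2\rho,\lambda}}.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:log}
Some unbounded factor in $\lambda$ is necessary in Theorem~\ref{thm:ss}. Let $G=GL_3$, let $\lambda=(j,0,-j)$, and let $\gamma\in K$ be regular and diagonal. Then $|D(\gamma)|^{1/2}O_\gamma(\tau_\lambda)$ is the value at $\gamma$ of the Satake transform of $\tau_\lambda$. This is $q^{\ip{\rho,\lambda}}$ times the constant term of the Hall--Littlewood polynomial $P_\lambda(\,\cdot\,;q^{-1})$ \cite[Chapter V]{Mac95}. As $q\to\infty$, this constant term tends to that of the Schur polynomial, which is $j+1$.
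\end{rem}

\subsection{Twisted classes}

Let $\theta$ be as in Theorem~\ref{thm:twisted}, and let $e$ be its order. Over $\cO_E$ it is a pinned automorphism of $\bG$. Replacing the embedding of Section~\ref{subsec:groups} by the sum of its $\theta$-twists, we may assume that the trace form is $\theta$-invariant. Let $C$ be an orbit of the action $\gamma\mapsto g\gamma\theta(g)^{-1}$. We define $\beta$ and $\mu_C$ as in Definition~\ref{def:mu}, with $A=\Ad(\gamma)\circ\theta$.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:twisted}}]
We follow the proof of Theorem~\ref{thm:main}, with $\gamma=g\gamma_0\theta(g)^{-1}$. Three points change.

First, $C$ meets $\bB$, because every automorphism of $\bG_{\bF}$ preserves a Borel subgroup \cite[Theorem 7.2]{Ste68}.

Second, $\Ad$ need not have finite fibers on $C$. We choose the $x_i$ instead among the traces from $E[G]$ to $F[G]$ of the $E$-multiples of the matrix entries. These traces generate $F[G]$. Their degrees are bounded, since Frobenius acts through a fixed pinned automorphism.

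Third, in Proposition~\ref{prop:det} we now have $A=\Ad(tk_2\theta(k_1))\circ\theta$. This still maps $L_0$ onto $L_1$ and preserves $\fb'$, but it acts on $\fb'/\fn'\cong\ft$ by $\theta$. So $\nu$ lies in $\fb'$, and not necessarily in $\fn'$. This affects only the third term of \eqref{eq:beta}.

Let $H,\tilde H\in\ft$ be the images of $\eta,\tilde\eta$. That term equals $\ip{(1-\theta)H,\theta\tilde H}$. The $X_j$ in \eqref{eq:chain} are simultaneously triangularizable, with eigenvalues at most $\Delta^{1/M}$. Letting $M\to\infty$, we see that the eigenvalues of $\nu$ lie in $\bO$. The weights of the embedding generate $X^*(\bT)$, so $(1-\theta)H\in L$, and likewise $(1-\theta)\tilde H\in L$. Now $(1-\theta)H$ is orthogonal to the $\theta$-fixed vector $\sum_{i=0}^{e-1}\theta^i\tilde H$, and
\[
e\,\theta\tilde H-\sum_{i=0}^{e-1}\theta^i\tilde H\in\Z[\theta](1-\theta)\tilde H\subset L.
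\]
So the third term lies in $e^{-1}\bO$. Applying the end of Step 3 to $e\beta$, we obtain Proposition~\ref{prop:det} with the bound $|e|^{-m}\Delta\ll\Delta$. The rest of the proof is unchanged.
\end{proof}

\section{Applications}\label{sec:app}

In this section we deduce the two corollaries stated in the introduction.

\subsection{Uniform temperedness}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:temp}}]
Let $r$ be the semisimple rank of $\bG$. The image of $C$ in $G/G_{\mathrm{der}}$ is a point. So a cocharacter $\lambda$ for which $K\lambda(\varpi)K$ meets $C$ is determined by the $r$ integers $\ip{\alpha,\lambda}$, with $\alpha$ simple. These lie between $0$ and $\ip{2\rho,\lambda}$. Hence there are $\ll2^{jr}$ such $\lambda$ with $2^j\le1+\ip{\rho,\lambda}<2^{j+1}$. Since $\dim C\le\dim G-r$, the bound \eqref{eq:unram} gives
\[
\mu_C(|f|)\ll\sum_{j\ge0}2^{j(r+\dim C-\dim G-1)}\le2.\qedhere
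\]
\end{proof}

\subsection{Adelic orbital integrals}

We use the following result of Kottwitz \cite[Proposition 7.1 and Corollary 7.3]{Kot86}. Let $G$ be unramified and simply connected, and let $\gamma\in K$ be semisimple. If $1-\alpha(\gamma)$ is zero or a unit for every root $\alpha$, then $O_\gamma(\mathbf 1_K)=1$.

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:global}}]
In this proof, constants may depend on $k$, $G$, $S$, the $K_v$ and $\epsilon$. We may assume that every local orbital integral is nonzero.

For $v\in S$, the element $\gamma$ is conjugate into $K_v$, so $|D(\gamma)|_v\ll1$. For $v\notin S$, the number $|D(\gamma)|_v$ is at most the spectral radius of $\Ad\gamma$ on the exterior algebra of $\fg$. As $\gamma$ is conjugate into the support of $\tau_{\lambda_v}$, this gives
\[
|D(\gamma)|_v\le q_v^{\ip{2\rho,\lambda_v}}.
\]
Let $S_1$ be the set of $v\notin S$ with $\lambda_v\ne0$. Let $S_2$ be the set of remaining finite places with $|D(\gamma)|_v<1$. By the product formula,
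\begin{equation}\label{eq:S2}
\prod_{v\in S_2}q_v\le|D(\gamma)|_\infty\prod_{v\in S\cup S_1}|D(\gamma)|_v\ll|D(\gamma)|_\infty Q .
\end{equation}

Outside $S\cup S_1\cup S_2$ the local integral equals $1$, by Kottwitz's result. At $v\in S$, the group $K_v$ lies in finitely many Cartan double cosets over a splitting field. So $|D(\gamma)|_v^{1/2}O_\gamma(\mathbf 1_{K_v})\ll1$, by Theorem~\ref{thm:main} and Lemma~\ref{lem:compare}. At $v\in S_1\cup S_2$ we apply Theorem~\ref{thm:ss}, whose constant $c$ does not depend on $v$. Using the product formula once more,
\[
\prod_{v<\infty}O_\gamma(\tau_v)\ll\bigl(|D(\gamma)|_\infty Q\bigr)^{1/2}\;c^{|S_2|}\prod_{v\in S_1}c\,(1+\ip{\rho,\lambda_v})^{\dim G}.
\]
Only finitely many places have $q_v$ below a given bound. Hence the product over $S_1$ is $\ll Q^\epsilon$, and $c^{|S_2|}\ll\prod_{v\in S_2}q_v^{\epsilon}$. The claim follows from \eqref{eq:S2}.
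\end{proof}

\end{document}
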